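\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\HH{{\mathbb H}}
\newcommand\hH{\widehat{\mathbb H}}
\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\DD{{\mathcal D}}
\newcommand\eps{\varepsilon}
\newcommand\id{\operatorname{id}}
\newcommand\Aff{\operatorname{Aff}}
\newcommand\disp{\operatorname{disp}}
\newcommand\rad{\operatorname{rad}}
\newcommand\diam{\operatorname{diam}}
\newcommand\inter{\operatorname{int}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[The annulus theorem in the Heisenberg group]{Quasiconformal maps of the Heisenberg group\\ and the annulus theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the annulus theorem for quasiconformal and for bi-Lipschitz maps of the Heisenberg groups, with bounds that depend only on the dimension and on the distortion of the given map. As a consequence, the quasi-isometry group of complex hyperbolic space has a simple subgroup of index at most two, and every quasiconformal map of the boundary sphere is isotopic, through uniformly quasiconformal maps, to the identity or to complex conjugation.
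\end{abstract}

\maketitle

\section{Introduction}

\noindent
Many constructions with quasiconformal maps require one to keep a given map on one set and to make it trivial on another. In Euclidean spaces this is made possible by the annulus theorem of Sullivan~\cite{Su}. Among the boundaries of the other rank one symmetric spaces, only the compactified Heisenberg groups carry quasiconformal maps that are not conformal~\cite{Pa}. The analytic theory of these maps is well developed~\cite{KR,HK}, but, to our knowledge, the annulus theorem has remained open, even in the first Heisenberg group. A quasiconformal map has to respect the contact structure, so it cannot be interpolated by a partition of unity, and it is too rough to be cut off by means of a Hamiltonian. In this paper we prove the annulus theorem in all Heisenberg groups.

We need a few definitions in order to state the results. Fix $n\ge1$, and let $\omega$ be the standard symplectic form on $\C^n$. The \emph{Heisenberg group} is $\HH=\C^n\times\R$ with the product
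$$
(z,t)(z',t')=\big(z+z',\,t+t'+\tfrac12\omega(z,z')\big).
$$
It carries the Kor\'anyi metric $d(p,q)=\|p^{-1}q\|$, where $\|(z,t)\|=(|z|^4+16t^2)^{1/4}$. This metric is comparable to the Carnot--Carath\'eodory metric. A \emph{similarity} is a dilation $\delta_s(z,t)=(sz,s^2t)$, $s>0$, followed by a left translation. The \emph{conjugation} is the isometry $\sigma(z,t)=(\bar z,-t)$.

An embedding $f$ of an open subset of $\HH$ into $\HH$ is \emph{$K$-quasiconformal} if
$$
\limsup_{r\to0}\frac{\max\{d(f(p),f(q)) : d(p,q)=r\}}{\min\{d(f(p),f(q)) : d(p,q)=r\}}\le K
$$
at every point $p$. It is \emph{pointwise $K$-bi-Lipschitz} if, for every $p$, all limit values of $d(f(p),f(q))/d(p,q)$ as $q\to p$ lie in $[1/K,K]$. For homeomorphisms of $\HH$ the latter condition is quantitatively equivalent to the usual bi-Lipschitz condition. We treat the two classes together and speak of \emph{$K$-embeddings} and \emph{$K$-homeomorphisms}. A statement that uses these terms holds in each of the two senses.

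\begin{theorem}\label{T:Ann}
For every $K$ there is $K'=K'(K,n)$ such that every $K$-embedding $f\colon B(0,2)\to\HH$ agrees on $B=B(0,1)$ with a $K'$-homeomorphism of $\HH$ that, outside $B(0,2)$, is a similarity or a similarity composed with $\sigma$.

If $f_0,f_1$ are two such embeddings and $f_0(\overline B)\subset f_1(B)$, then the region $f_1(B)\setminus f_0(\overline B)$ is the image of the shell $\{1/2<\|p\|<1\}$ under a $K''$-embedding, for some $K''$.
\end{theorem}

We derive this from a cut-off theorem that holds on arbitrary open sets. Let $\disp f=\sup_p d(f(p),p)$.

\begin{theorem}\label{T:Cut}
There is $C=C(n)$, and for every $K$ there is $K'=K'(K,n)$, with the following property. Let $\Omega\subset\HH$ be open, let $\rho>0$, and let $f$ be a $K$-embedding of the $\rho$-neighborhood of $\Omega$ with $\disp f\le\rho/C$. Then there is a $K'$-homeomorphism $F$ of $\HH$ such that $\disp F\le C\disp f$ and

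\smallskip\noindent
{\rm (i)} $F(p)=p$ if $p\notin\Omega$;

\smallskip\noindent
{\rm (ii)} $F(p)=f(p)$ if $B(p,\rho)\subset\Omega$;

\smallskip\noindent
{\rm (iii)} $F(p)=p$ if $p\in\Omega$ and $f$ is the identity on $B(p,\rho)$.
\end{theorem}

The sphere $\hH=\HH\cup\{\infty\}$ is the boundary of the complex hyperbolic space of complex dimension $n+1$, and the group $G$ of its quasiconformal homeomorphisms is the quasi-isometry group of that space; see~\cite{Pa,BS}. Let $G_0$ be the subgroup generated by the elements that are the identity on some non-empty open set.

\begin{theorem}\label{T:Group}
The group $G_0$ is simple, and $G=G_0\cup\sigma G_0$. Every $K$-quasiconformal element of $G$ is isotopic to $\id$ or to $\sigma$ through $K'$-quasiconformal maps, where $K'=K'(K,n)$.
\end{theorem}

For even $n$ the map $\sigma$ reverses orientation, so the index of $G_0$ is two. For odd $n$ we do not determine whether it is one or two. Note that in the quaternionic and octonionic cases the quasi-isometry group is the isometry group, by Pansu's theorem~\cite{Pa}.

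Let us compare our argument with the Euclidean ones. Kirby~\cite{Ki} immerses a punctured torus in $\R^m$, lifts a map that is close to the identity, fills the puncture by the Schoenflies theorem, and passes to the universal cover; see also~\cite{EK}. To keep the distortion bounded, Sullivan~\cite{Su} replaces the torus by a closed almost parallelizable hyperbolic manifold, whose universal cover is conformally a ball. A detailed account is given by Tukia and V\"ais\"al\"a~\cite{TV1}. The conformal automorphisms of a Kor\'anyi ball do not act on it cocompactly, so this step has no direct counterpart in $\HH$. We keep the idea of lifting and filling, but we use no closed manifold. We immerse $\Omega$ itself, with infinitely many small balls removed.

This immersion, constructed in Lemma~\ref{L:Wrap}, is the main point of the paper. Locally it comes from Gromov's $h$-principle for contact immersions~\cite{Gr,EM}, which gives no estimates. The estimates come from arranging that only finitely many local problems have to be solved, up to similarity. This use of finiteness is due to Carleson~\cite{Ca} and to Tukia and V\"ais\"al\"a~\cite{TV2}.

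The closest earlier results in $\HH$ rely on the quasiconformal flows of Kor\'anyi and Reimann~\cite{KR}. In the constructions of uniformly quasiregular maps in~\cite{BFP,FLP}, such flows take the place of the annulus theorem for particular maps that are smooth in the region concerned.

Finally, Theorem~\ref{T:Cut} is local, and so it applies on every contact manifold. We record one consequence in Corollary~\ref{C:Frag}.

\subsection{Notation and terminology}
The open ball with center $p$ and radius $r$ is $B(p,r)$. For a ball $B$, open or closed, $\rad B$ is its radius and $\lambda B$ is the concentric ball of radius $\lambda\rad B$. ``Near $A$'' means ``on some neighborhood of $A$''. A quantity is \emph{controlled} if it is bounded in terms of $K$ and $n$. Constants $C_0,C_1,\dots$ depend only on $n$. We often omit the sign of composition.

\section{Quasiconformal and contact maps}\label{S:Prelim}

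\noindent
We use two results from the analytic theory.

\smallskip\noindent
(Q1) There are $c>1$ and a distortion function $\eta$, depending only on $K$ and $n$, such that every $K$-quasiconformal embedding of $B(p,cr)$ is $\eta$-quasisymmetric on $B(p,r)$; see~\cite{KR,HK}.

\smallskip\noindent
(Q2) If $f$ is quasiconformal, then for almost every $p$ there is an automorphism $\Lambda(z,t)=(Lz,\lambda t)$, where $L$ is real linear, $L^*\omega=\lambda\omega$, and $\lambda\ne0$, such that $d\big(f(pq),f(p)\Lambda(q)\big)=o(\|q\|)$ as $q\to0$; see~\cite{Pa}.

\smallskip
A pointwise $K$-bi-Lipschitz embedding is $K^2$-quasiconformal. It changes lengths of curves by a factor of at most $K$, and $d$ is comparable to a length metric. So in this case (Q1) holds with a controlled bi-Lipschitz constant in place of $\eta$. In both senses, inverses and compositions of $K$-embeddings have controlled distortion.

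Balls are connected, so invariance of domain gives the following.

\smallskip\noindent
(Q3) Let $f$ be an embedding defined near the closure of $B=B(p,r)$. If a ball contains $f(p)$ and misses $f(\partial B)$, then it is contained in $f(B)$.

\smallskip
We call a $K$-embedding $f$ of $B(0,2)$ \emph{normalized} if $f(0)=0$ and, in the quasiconformal case, $\diam f(B(0,1))=1$. Applying (Q1) along chains of balls, we see that the normalized $K$-embeddings form a normal family, and that all limits are locally quasisymmetric, respectively bi-Lipschitz, with controlled constants. By (Q3), the limits are injective. Thus:

\smallskip\noindent
(Q4) The closure of the set of normalized $K$-embeddings under locally uniform convergence is compact and consists of embeddings of controlled distortion.

\smallskip
We now turn to smooth maps. The form $\alpha=dt-\frac12\omega(z,dz)$ is a left invariant contact form on $\HH$. Put $\xi=\ker\alpha$. A \emph{contact map} is a smooth map $g$ of an open set into $\HH$ such that $g^*\alpha$ is a positive multiple of $\alpha$. It is a local diffeomorphism and is locally bi-Lipschitz in the metric $d$, but it need not be injective. A bijective contact map of $\HH$ is a \emph{contactomorphism}.

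For a smooth function $H$, let $Z_H$ be the section of $\xi$ with $d\alpha(Z_H,\cdot)=-dH$ on $\xi$. Then $Z_uv=-Z_vu$ for all functions $u,v$. The vector fields whose flows consist of contact maps are exactly the fields
$$
X_H=H\partial_t+Z_H .
$$
Such a field can be cut off by multiplying its \emph{Hamiltonian} $H=\alpha(X_H)$ by a bump function.

Let $\Aff$ be the group generated by the left translations and by the automorphisms in (Q2) with $\lambda>0$. It is a connected Lie group. Its elements are bi-Lipschitz contactomorphisms, and they are affine maps of $\R^{2n+1}$.

\begin{lemma}\label{L:Smooth}
{\rm (a)} Let $E$ be compact, let $U$ be open, and let $a_s$, $0\le s\le1$, be a smooth path in $\Aff$ with $a_0=\id$ and $a_s(E)\subset U$. Then $a_1$ agrees on $E$ with a contactomorphism that has compact support in $U$.

{\rm (b)} If $0<r<r'$ and $\lambda\ge1$, then there is a contactomorphism that is the identity on $B(0,r)$ and equals $\delta_\lambda$ outside $B(0,r')$.
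\end{lemma}

\begin{proof}
For (a), cut off the Hamiltonian of $a_s$ outside a neighborhood of $\bigcup_s a_s(E)$. For (b), multiply the Hamiltonian of the flow $\delta_{e^s}$ by a function that vanishes on $B(0,r)$ and equals 1 near $\HH\setminus B(0,r')$, and flow for the time $\log\lambda$.
\end{proof}

The contactomorphisms in this lemma are bi-Lipschitz. By (a), a compact subset of an open ball can be moved into any smaller ball inside it: one first contracts toward the center and then translates.

\section{Filling a hole}\label{S:Fill}

\noindent
The next lemma takes the place of Gehring's quasiconformal Schoenflies theorem~\cite{Ge}. Its proof adapts the wrapping construction of Edwards; see~\cite{EK,Si}. Let $S(a,b)=\{e^a<\|p\|<e^b\}$.

\begin{lemma}\label{L:Fill}
There is $\eps_0=\eps_0(n)>0$ with the following property. If $f$ is a $K$-embedding of $S(-10,10)$ and $\disp f\le\eps_0$, then there is an embedding $\hat f$ of $B(0,e^{10})$ of controlled distortion such that $\hat f=f$ on $S(1/2,10)$ and $\disp\hat f\le C_0\disp f$.
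\end{lemma}

\begin{proof}
Put $\eps=\disp f$, $T=\delta_{e^{-3}}$, and $f_j=T^jfT^{-j}$. By Lemma~\ref{L:Smooth}(b), we can fix a contactomorphism $\gamma$ that equals $T$ for $\|p\|\le e^{-1}$ and is the identity for $\|p\|\ge1$. Consider
$$
g=(\gamma f_0\gamma^{-1})\circ f_1^{-1}\circ(\gamma f_1\gamma^{-1}).
$$
If $\eps_0$ is small, each of the three factors is defined on $S(-6,2)$ and moves its points by $O(\eps)$. For the middle factor this uses (Q3). Hence $g$ is an embedding of $S=S(-11/2,3/2)$ of controlled distortion, and $\disp g=O(\eps)$.

On $S(1/2,3/2)$ all the maps $\gamma^{\pm1}$ in the formula act as the identity, so $g=f_0f_1^{-1}f_1=f$. On $S(-11/2,-9/2)$ they act as $T^{\pm1}$, so
$$
g=f_1f_1^{-1}f_2=T^2fT^{-2}=T^2gT^{-2}.
$$
Therefore the formulas
$$
\hat f=f\ \text{ on } S(1/2,10),\qquad \hat f=T^{2k}gT^{-2k}\ \text{ on } T^{2k}S,\quad k\ge0,
$$
agree on the overlaps. We set $\hat f(0)=0$. Then
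\begin{equation}\label{E:Cone}
d(\hat f(p),p)\le C_1\eps\|p\|
\end{equation}
for all $p$. If $\hat f(p)=\hat f(q)$, then either $p=q=0$, or $\|p\|/\|q\|$ is close to 1. In the latter case $p$ and $q$ lie in one of the above shells, and so $p=q$. Thus $\hat f$ is an embedding. Its distortion is controlled on each shell, independently of $k$, and it is controlled at the origin by~\eqref{E:Cone}.
\end{proof}

\section{Contact immersions near hyperplanes}\label{S:HPrinciple}

\noindent
For a contact map $\iota$ and a point $p$, let $J\iota(p)$ be the unique element of $\Aff$ that has the same value at $p$ as $\iota$ and the same differential on $\xi_p$. These \emph{jets} obey the chain rule. A \emph{formal map} on an open set $V\subset\HH$ is a smooth map $\Phi\colon V\to\Aff$. Its \emph{underlying map} is $\iota(p)=\Phi(p)(p)$. We say that $\Phi$ is \emph{holonomic} on an open set if $\iota$ is contact and $\Phi=J\iota$ there.

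The following lemma is a case of Gromov's $h$-principle for contact immersions~\cite[\S3.4.3]{Gr}. Since the source and the target have the same dimension and $\Sigma$ has codimension one, we include a proof. It follows the holonomic approximation method of Eliashberg and Mishachev~\cite{EM}.

\begin{lemma}\label{L:HP}
Let $\Phi$ be a formal map on $V$ that is holonomic near a relatively closed set $A\subset V$. Let $\Sigma\subset V$ be a finite union of compact subsets of affine hyperplanes. Then there is a formal map that is holonomic near $A\cup\Sigma$ and agrees with $\Phi$ near $A$ and outside a prescribed neighborhood of $\Sigma$.
\end{lemma}

\begin{proof}
We may treat $\Sigma$ piece by piece, adding each finished piece to $A$. At a single point outside $A$ it suffices to make $\Phi$ constant nearby, since constant formal maps are holonomic.

A hyperplane $\{v=0\}$, where $v$ is an affine function, is tangent to $\xi$ at no more than one point, and we treat such points first. At any other point, $Z_v$ is a non-zero vector tangent to the hyperplane. So we can complete $v$ to affine coordinates $u_1,\dots,u_m,v$, where $m=2n$, such that $Z_{u_j}v=-Z_vu_j\ne0$ near this point for all $j$. It is therefore enough to treat a cube
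$$
I=\{v=0,\ 0\le u_j\le1\text{ for all }j\}\subset V
$$
near which none of the functions $Z_{u_j}v$ vanishes. For the rest of this proof, distances are Euclidean in these coordinates.

Let $\iota$ be the underlying map of $\Phi$. Given $0\le l\le m$, write $y(p)=(u_1(p),\dots,u_l(p))$ and $I_y=\{p\in I: y(p)=y\}$. An \emph{$l$-family} is a smooth family of contact maps $\iota_y$, $y\in[0,1]^l$, defined on the $\eta$-neighborhoods of the slices $I_y$ for some $\eta>0$, such that

\smallskip\noindent
(1) there is an open set $O\supset A$ on which every $\iota_y$ agrees with $\iota$, wherever it is defined;

\smallskip\noindent
(2) the map $p\mapsto J\iota_{y(p)}(p)$ on $I$ is homotopic to $\Phi|_I$ by a homotopy that is stationary near $A\cap I$.

\smallskip
We construct such families by descending induction on $l$.

\smallskip\noindent
\emph{Step 1: the case $l=m$.}
Let $g=(g_z,g_t)$ be a contact map with $Jg(0)=\id$. Taylor's formula gives
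$$
g_z=z+O(|t|+|z|^2),\qquad g_t=t+P(z)+O(|z||t|+t^2+|z|^3),
$$
where $P$ is a quadratic form. Hence $\delta_s^{-1}g\delta_s$ extends smoothly to $s=0$, where it equals $(z,t+P(z))$. This limit preserves $\xi$, so $P=0$.

Let $s\colon I\to[0,1]$ be a smooth function that equals 1 near $A\cap I$ and is supported where $\Phi$ is holonomic. Let $\delta_{p,s}$ be the dilation by $s$ centered at $p$. For $p\in I$, put
$$
\iota_p=\Phi(p)\circ\delta_{p,s(p)}^{-1}\circ\big(\Phi(p)^{-1}\iota\big)\circ\delta_{p,s(p)}
$$
if $s(p)>0$, and $\iota_p=\Phi(p)$ if $s(p)=0$. By the previous paragraph this family is smooth. We have $J\iota_p(p)=\Phi(p)$, and $\iota_p=\iota$ if $s(p)=1$. So, for small $\eta$ and $O$, it is an $m$-family.

\smallskip\noindent
\emph{Step 2: from $l$ to $l-1$.}
Write $y=(y',s)$ and $u=u_l$. Changing the sign of $v$ if necessary, we assume that $Z_uv>0$ near $I$. Let $\kappa$ be a smooth compactly supported function that vanishes near $A$ and equals 1 near $I\setminus O$. For a large integer $N$, let $h^\tau$ be the flow of the Hamiltonian $\kappa\sin(\pi Nu)/(\pi N)$. Its vector field
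$$
\kappa\cos(\pi Nu)\,Z_u+\frac{\sin(\pi Nu)}{\pi N}\,X_\kappa
$$
is bounded independently of $N$. On the wall $W_i=\{u=i/N\}$ it equals $(-1)^i\kappa Z_u$, which is tangent to $W_i$. So the flow preserves the walls and the slabs between them.

A short trajectory that starts on $I$ stays in $O$ or stays where $\kappa=1$. We can therefore fix $\tau>0$ and $b>0$, independent of $N$, such that up to the time $\tau$ the points of $I$ move by less than $\eta/4$, and
\begin{equation}\label{E:Wall}
h^\tau(I\cap W_i)\subset O\cup\{(-1)^iv>2b\},\qquad 0\le i\le N.
\end{equation}

Let $\beta$ be a smooth function that vanishes on $(-\infty,-b]$ and equals 1 on $[b,\infty)$. Fix $y'$ and abbreviate $\iota_s=\iota_{(y',s)}$. The field $Y_s=-(d\iota_s)^{-1}\partial_s\iota_s$ is a contact field that vanishes on $O$, and the value of $\iota_s$ is constant along its trajectories. For $1\le i\le N$, let $\theta_i$ be the flow, from $s=(i-1)/N$ to $s=i/N$, of the Hamiltonian $\beta\big((-1)^iv\big)\,\alpha(Y_s)$. Put
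$$
g_i=\iota_{(i-1)/N}\circ\theta_i^{-1}.
$$
For large $N$, uniformly in $y'$, the map $g_i$ is defined on the $\eta/2$-neighborhood of $I_{(y',i/N)}$, and there $\theta_i$ is within $O(1/N)$ of the identity in $C^1$. Moreover, $g_i=\iota$ on $O$, and
$$
g_i=\iota_{i/N}\ \text{ where }(-1)^iv>2b,\qquad
g_i=\iota_{(i-1)/N}\ \text{ where }(-1)^{i-1}v>2b .
$$
By~\eqref{E:Wall}, the maps $g_i$ and $g_{i+1}$ agree near $h^\tau(I_{y'})\cap W_i$. Using $g_i$ between $W_{i-1}$ and $W_i$, we obtain a contact map $g_{y'}$ near $h^\tau(I_{y'})$. It depends smoothly on $y'$.

We claim that the maps $g_{y'}h^\tau$ form an $(l-1)$-family. Property (1) holds, with a smaller $O$, because $h^\tau=\id$ near $A$. If $p\in I$ and $q=h^\tau(p)$, then $Jg_{y'(p)}(q)$ is within $O(1/N)$ of $J\iota_{y(p)}(q)$, and the two are equal near $A$. Hence the jet map of the new family is homotopic to $p\mapsto J(\iota_{y(p)}h^\tau)(p)$. Letting $\tau$ decrease to 0, we deform this to the jet map of the old family. Both homotopies are stationary near $A$, which proves (2).

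\smallskip\noindent
\emph{Step 3: conclusion.}
A $0$-family is a single contact map $\iota'$, defined near $I$ and equal to $\iota$ near $A$. A thin neighborhood of $I$ retracts onto $I$ along short segments. So, by (2), the formal maps $J\iota'$ and $\Phi$ are smoothly homotopic near $I$, by a homotopy that is stationary near $A$. We substitute a bump function for the parameter of this homotopy and obtain the required formal map.
\end{proof}

\section{Immersions of perforated domains}\label{S:Wrap}

\noindent
The left translates of $[-\frac12,\frac12]^{2n}\times[-\frac14,\frac14]$ by the lattice $\Z^{2n}\times\frac12\Z$ tile $\HH$. Applying a dilation, we obtain a lattice $\Gamma$ with a tile $Q\subset B(0,1)$. The lattices $\Gamma_k=\delta_{2^{-k}}\Gamma$, $k\ge0$, increase with $k$, and each point of $\HH$ is at distance less than $2^{-k}$ from $\Gamma_k$. An image of $Q$ under a similarity is called a \emph{box}. The faces of a box lie in affine hyperplanes, and contractions toward its center map the box into its interior.

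For a closed ball $D$ we write $D^*=e^{20}D$. A \emph{partial immersion} of an open set $\Omega$ is a triple $(\Phi,A,\DD)$, where

\smallskip\noindent
-- $\Phi$ is a formal map on $\Omega$, and $A\subset\Omega$ is relatively closed;

\smallskip\noindent
-- $\DD$ is a family of closed balls, called \emph{holes}, such that the balls $D^*$, $D\in\DD$, are pairwise disjoint, lie in $A$, and form a locally finite family in $\Omega$;

\smallskip\noindent
-- $\Phi$ is holonomic near $A\setminus\bigcup_{D\in\DD}\inter D$.

\begin{lemma}\label{L:Step}
Let $B$ be a ball with $4B\subset\Omega$. A partial immersion $(\Phi,A,\DD)$ can be changed inside $2B$ to a partial immersion $(\Phi',A',\DD')$ such that $A'\supset A\cup\overline B$, $\Phi'=\Phi$ near $A$, and $\DD'$ consists of $\DD$ and finitely many new holes $D$ with $D^*\subset2B\setminus A$.
\end{lemma}

\begin{proof}
The largest open set on which $\Phi$ is holonomic, together with the interiors of the holes, is a neighborhood $U$ of $A$. Tile $\HH$ by small congruent boxes and consider those that meet $\overline B$. We may assume that all of them lie in $2B$, and that those that meet $A$ lie in $U$. Let $A_1$ be the union of $A$ and the latter boxes. Then $(\Phi,A_1,\DD)$ is a partial immersion.

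Let $\Sigma$ be the union of the boundaries of the remaining boxes. We apply Lemma~\ref{L:HP} to $\Sigma$ and to the closed set $A_1\setminus\bigcup\inter D$, making changes only in $2B\setminus A$. After this, $\Phi$ is holonomic near $\Sigma$.

Let $Q'$ be one of the remaining boxes. Its interior misses $A_1$, and $\Phi$ is holonomic on $Q'$ outside a compact set $E\subset\inter Q'$. Choose a closed ball $D$ about the center of $Q'$ with $D^*\subset\inter Q'$. By Lemma~\ref{L:Smooth}(a), there is a contactomorphism $g$, compactly supported in $\inter Q'$, with $g^{-1}(E)\subset\inter D$. We replace $\Phi$ by $p\mapsto\Phi(g(p))\circ Jg(p)$, which is holonomic near $Q'\setminus\inter D$. We then add $Q'$ to $A_1$ and $D$ to $\DD$. Doing this for each $Q'$ proves the lemma.
\end{proof}

Given an open set $\Omega$, we put
$$
r(p)=\min\{1,\ d(p,\HH\setminus\Omega)/100\}.
$$
The immersion in the next lemma magnifies $\Omega$ near $p$ by a factor of about $1/r(p)$, and yet it moves all points by a bounded amount.

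\begin{lemma}\label{L:Wrap}
There is $L=L(n)\ge1$ such that every open set $\Omega\subset\HH$ has a partial immersion $(\Phi,\Omega,\DD)$ whose underlying map $\iota$ has the following properties, where $\Omega'=\Omega\setminus\bigcup_{D\in\DD}\inter D$.

\smallskip\noindent
{\rm (a)} If $D\in\DD$ and $p\in D^*$, then $r(p)/L\le\rad D$ and $\rad D^*\le3r(p)$.

\smallskip\noindent
{\rm (b)} If $p\in\Omega'$, then for all $q,q'$ in the ball $V_p=B(p,r(p)/L)$,
$$
d(q,q')/L\le r(p)\,d(\iota(q),\iota(q'))\le L\,d(q,q').
$$

\noindent
{\rm (c)} $d(\iota(p),p)\le L$ for all $p\in\Omega$.

\smallskip\noindent
{\rm (d)} If $d(p,\HH\setminus\Omega)\ge200$, then $\iota(p)=p$ and $p$ lies in no $D^*$.
\end{lemma}

\begin{proof}
We first choose a Whitney cover. Consider all pairs $j=(c_j,k_j)$, with $k_j\ge0$ and $c_j\in\Gamma_{k_j}$, such that the ball $B_j=B(c_j,2^{-k_j})$ contains a point $p$ with $2^{-k_j}\le r(p)<2^{1-k_j}$. These balls cover $\Omega$. The function $r$ is $\frac1{100}$-Lipschitz, so
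\begin{equation}\label{E:Whitney}
0.95\le2^{k_j}r\le2.05\quad\text{on }4B_j,
\end{equation}
and in particular $4B_j\subset\Omega$. We call $i$ and $j$ \emph{neighbors} if $4B_i$ meets $4B_j$. In this case $|k_i-k_j|\le1$.

Let $e_j(p)=\delta_{2^{k_j}}(c_j^{-1}p)$. This similarity maps $B_j$ onto $B(0,1)$. Let $q_j$ be a point of $\Gamma$ nearest to $c_j$. We denote the left translation by $q_j$ by the same symbol. If $i$ and $j$ are neighbors, then $e_j(c_i)$ lies in a fixed bounded subset of $\Gamma_1$, and $q_j^{-1}q_i$ lies in a fixed bounded subset of $\Gamma$. Hence the \emph{relative position}
$$
(e_ie_j^{-1},\ q_j^{-1}q_i)
$$
belongs to a finite set that depends only on $n$. In particular, the number of neighbors is bounded. So we can color the indices with $M=M(n)$ colors in such a way that distinct neighbors have different colors.

The \emph{type} of a partial immersion $(\Phi,A,\DD)$ at $j$ consists of the formal map
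$$
x\mapsto q_j^{-1}\circ\Phi(e_j^{-1}x)\circ e_j^{-1},\qquad x\in B(0,4),
$$
the set $e_j(A\cap4B_j)$, and the balls $e_j(D)$ for which $D^*$ meets $4B_j$. We construct partial immersions $(\Phi^\nu,A^\nu,\DD^\nu)$, $0\le\nu\le M$, such that $A^\nu$ contains all $B_j$ of the first $\nu$ colors, and such that their types belong to a finite list that depends only on $n$.

Fix a smooth function $\chi\ge0$ that is supported in $B(0,2)$ and is positive on $B(0,1)$, and let $\chi_j=\chi\circ e_j/\sum_i\chi\circ e_i$. Let $\Phi^0(p)$ be the similarity with ratio $\sum_j\chi_j(p)2^{k_j}$ that sends $p$ to the convex combination
$$
\sum_j\chi_j(p)\,q_je_j(p)\in\R^{2n+1}.
$$
Let $A^0$ be the union of the closed balls $\overline{B_j}$ such that $k_i=0$ for all neighbors $i$ of $j$, and let $\DD^0$ be empty. If $k_i=0$, then $q_i=c_i$ and $q_ie_i=\id$. So $\Phi^0\equiv\id$ near $A^0$, and we have a partial immersion. The set $A^0$ contains all points $p$ with $d(p,\HH\setminus\Omega)\ge200$.

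Left translations are affine and thus commute with convex combinations. Therefore the type at $j$ is determined by the relative positions of the neighbors of $j$ and by the information as to which of them were used in $A^0$. This leaves finitely many possibilities.

Suppose that the stage $\nu-1$ has been constructed for all $\Omega$. For each type that occurs, we fix one modification given by Lemma~\ref{L:Step}, written in the coordinates in which $B_j=B(0,1)$. Whether a change inside $2B_j$ satisfies the conclusions of that lemma depends only on the data in $4B_j$. So the same modification, transported by $e_j$ and $q_j$, works at every index of this type. We apply it at all indices of the color $\nu$ at once, which is possible because their balls $4B_j$ are disjoint.

The new type at an index $i$ is determined by the old type at $i$, together with the relative positions and the old types of its neighbors of the color $\nu$. So the list of types is again finite, and the induction is complete.

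At the last stage $A^M=\Omega$, and (d) holds because nothing was changed near $A^0$. Each hole $D$ was created in some ball $2B_j$, with $D^*\subset 2B_j$, and $e_j(D)$ belongs to a finite list. With~\eqref{E:Whitney}, this gives (a). The maps $q_j^{-1}\iota e_j^{-1}$ on $B(0,4)$ also belong to a finite list. Each of them is bounded on $\overline{B(0,1)}$, and $d(q_j,c_j)\le1$, which gives (c). Each of them is contact, hence locally bi-Lipschitz, near the compact set $e_j(\overline{B_j}\cap\Omega')$, and this set is determined by the type. This gives (b).
\end{proof}

\section{Proof of Theorem~\ref{T:Cut}}\label{S:Cut}

\noindent
Conjugating by a dilation, we may assume that $\rho=L+300$. We take $\iota$, $\DD$, and $\Omega'$ from Lemma~\ref{L:Wrap} and refer to its properties (a)--(d). Put $\eps=\disp f$. Below, $\eps$ is assumed to be small in terms of $n$ alone, which is achieved by the choice of $C$.

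We first lift $f$ by $\iota$. Let $p\in\Omega'$. By (c), the map $f$ is defined at $\iota(p)$. By (b) and (Q3), the set $\iota(V_p)$ contains $B(\iota(p),L^{-2})$. So there is a unique point $\tilde f(p)\in V_p$ such that
$$
\iota(\tilde f(p))=f(\iota(p)),
$$
and it satisfies
\begin{equation}\label{E:Lift}
d(\tilde f(p),p)\le L\eps\,r(p).
\end{equation}
If $q\in\Omega'\cap\frac12V_p$, then $\tilde f(q)\in V_p$ by~\eqref{E:Lift}, and hence
\begin{equation}\label{E:Local}
\tilde f(q)=(\iota|_{V_p})^{-1}f\iota(q).
\end{equation}
Thus $\tilde f$ is continuous. If $\tilde f(q)=\tilde f(p)$, then $q\in\frac12V_p$ by~\eqref{E:Lift}, and then $q=p$ by~\eqref{E:Local}. By (b) and~\eqref{E:Local}, the distortion of $\tilde f$ on the interior of $\Omega'$ is controlled. This is true in the bi-Lipschitz sense as well, since the scaling factors of $\iota$ and of its local inverse cancel.

Next we fill the holes. For $D\in\DD$, a similarity takes $\inter D^*\setminus D$ onto $S(-10,10)$. By (a) and~\eqref{E:Lift}, it conjugates $\tilde f$ to an embedding with displacement at most $L^2\eps$. Lemma~\ref{L:Fill} gives an embedding of $\inter D^*$ that agrees with $\tilde f$ outside $\frac12D^*$. Let $F$ be this embedding on each $\inter D^*$, let $F=\tilde f$ on the rest of $\Omega$, and let $F=\id$ outside $\Omega$. By (a), \eqref{E:Lift}, and the bound in Lemma~\ref{L:Fill},
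\begin{equation}\label{E:Disp}
d(F(p),p)\le C_2\eps\,r(p)\quad\text{for all }p\in\HH.
\end{equation}
We may assume that $C_2\eps\le1$. Then $F$ is continuous on $\HH$, it maps $\Omega$ into itself, and $\disp F\le C_2\disp f$.

Suppose that $p,q\in\Omega$ and $F(p)=F(q)$. If one of these points lies in some $\frac12D^*$, then both lie in $\inter D^*$, by (a) and~\eqref{E:Disp}. Otherwise $F=\tilde f$ at both points. In either case $p=q$. So $F$ is injective. It is also proper, and therefore it is a homeomorphism of $\HH$ by invariance of domain.

The distortion of $F$ is controlled at every point of $\Omega$. If $p\notin\Omega$, then $F(p)=p$ and $r(q)\le d(p,q)/100$ for all $q$, so~\eqref{E:Disp} gives
$$
0.99\,d(p,q)\le d(F(p),F(q))\le1.01\,d(p,q).
$$
Hence the distortion is controlled at every point of $\HH$.

Property (i) holds by definition. If $B(p,\rho)\subset\Omega$, then by (d) the map $\iota$ is the identity on $V_p$ and $p$ lies in no $D^*$. So $F(p)=\tilde f(p)=f(p)$, which is (ii). Finally, suppose that $f=\id$ on $B(p,\rho)$. By (c), $\tilde f=\id$ on $\Omega'\cap B(p,7)$. If $p\in D^*$, then $D^*\subset B(p,7)$ by (a), and the displacement bound in Lemma~\ref{L:Fill} shows that this hole is filled by the identity. This proves (iii). \qed

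\medskip

We now pass to manifolds. Quasiconformal maps of a contact manifold are defined as in $\HH$, using a Carnot--Carath\'eodory metric. Darboux charts are locally bi-Lipschitz.

\begin{corollary}\label{C:Frag}
Let $\mathcal U$ be an open cover of a closed contact manifold with a Carnot--Carath\'eodory metric. There are $\eps>0$ and $N$ such that every $K$-homeomorphism $f$ with $\disp f\le\eps$ is a product of $N$ $K'$-homeomorphisms, each supported in a member of $\mathcal U$. Here $K'$ depends only on $K$, the metric, and $\mathcal U$.
\end{corollary}

\begin{proof}
Choose a cover by compact sets $E_1,\dots,E_N$ and a number $\tau>0$ such that the closed $(N+2)\tau$-neighborhood of each $E_i$ lies in a Darboux chart contained in a member of $\mathcal U$. Put $g_0=f$. Suppose that $\disp g_{i-1}$ is small and that $g_{i-1}$ is the identity on the closed $(N-i+1)\tau$-neighborhood of $E_1\cup\dots\cup E_{i-1}$.

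Apply Theorem~\ref{T:Cut} to $g_{i-1}$ in the $i$th chart, where $\Omega$ is the $(N+1)\tau$-neighborhood of $E_i$ and $\rho$ is a small fixed number. The resulting map $f_i$ agrees with $g_{i-1}$ on the $N\tau$-neighborhood of $E_i$. By (iii), the map $g_i=f_i^{-1}g_{i-1}$ satisfies the inductive assumption with $i$ in place of $i-1$. So, if $\eps$ is small enough, we reach $g_N=\id$, and $f=f_1\cdots f_N$.
\end{proof}

\section{Proofs of Theorems~\ref{T:Ann} and~\ref{T:Group}}\label{S:Final}

\noindent
To apply Theorem~\ref{T:Cut} to a map that is far from the identity, we start at a point of differentiability.

\begin{lemma}\label{L:Stable}
Let $f$ be a $K$-embedding of an open ball $B'$, and let $E\subset B'$ be compact. Then $f$ or $\sigma f$ agrees on $E$ with a compactly supported $K'$-homeomorphism of $\HH$, for some $K'$.
\end{lemma}

\begin{proof}
Choose a point $p\in B'$ as in (Q2). Replacing $f$ by $\sigma f$ if necessary, we may assume that $\lambda>0$. Then there is $a\in\Aff$ such that $d(a^{-1}f(q),q)=o(d(p,q))$ as $q\to p$. So, for small $\rho$, Theorem~\ref{T:Cut} applies to $a^{-1}f$ and $\Omega=B(p,2\rho)$. It gives a homeomorphism $h$ that is the identity outside $\Omega$ and equals $a^{-1}f$ on $B(p,\rho)$.

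By Lemma~\ref{L:Smooth}(a), there is a compactly supported contactomorphism $a'$ that agrees with $a$ on $\Omega$. Then $a'h=f$ on $B(p,\rho)$. By the same lemma, there is a contactomorphism $g$, compactly supported in $B'$, with $g(E)\subset B(p,\rho)$. We extend $fg^{-1}f^{-1}$ by the identity outside $f(B')$. The map
$$
(fg^{-1}f^{-1})\circ a'h\circ g
$$
has compact support and equals $f$ on $E$.
\end{proof}

A compactness argument, as in the Euclidean case~\cite{TV1}, makes this quantitative.

\begin{lemma}\label{L:Unif}
There are $K'$ and $R$, depending only on $K$ and $n$, such that for every normalized $K$-embedding $f$ of $B(0,2)$, one of the maps $f$ and $\sigma f$ agrees on $B(0,1)$ with a $K'$-homeomorphism supported in $B(0,R)$.
\end{lemma}

\begin{proof}
By (Q4), it is enough to find such constants for all $f$ near a given element $f_0$ of the closure of this family. By Lemma~\ref{L:Stable}, there is $k\in\{0,1\}$ such that $\sigma^kf_0$ agrees on $\overline{B(0,3/2)}$ with a compactly supported $K_0$-homeomorphism $F_0$.

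If $f$ is near $f_0$, then $F_0^{-1}\sigma^kf$ has small displacement on $B(0,3/2)$, and its distortion is bounded in terms of $K$, $K_0$, and $n$. Theorem~\ref{T:Cut}, with $\Omega=B(0,5/4)$ and $\rho=1/4$, gives a homeomorphism $h$ that agrees with this map on $B(0,1)$. Then $F_0h=\sigma^kf$ on $B(0,1)$, and the support and the distortion of $F_0h$ are bounded independently of $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Ann}]
After composing with a similarity, which in the bi-Lipschitz case is a translation, we may assume that $f$ is normalized. Let $F$ be the map from Lemma~\ref{L:Unif}, so that $\sigma^kF=f$ on $B$. Fix a contactomorphism $\gamma$ that is the identity on $B$ and equals $\delta_{R+1}$ outside $B(0,2)$. Then $\sigma^kF\gamma$ equals $f$ on $B$ and $\sigma^k\delta_{R+1}$ outside $B(0,2)$, and its distortion is controlled.

For the second statement, note that $f=f_1^{-1}f_0\delta_2$ is defined near $E=\frac12\overline B$ and maps $E$ into $B$. By Lemma~\ref{L:Stable}, we have $f=\sigma^kF$ on $E$, where $F$ has compact support. Choose $r<r'<1$ with $E\cup F(E)\subset B(0,r)$, and let $\gamma$ be given by Lemma~\ref{L:Smooth}(b) with a large $\lambda$. Then $\gamma^{-1}F\gamma$ is supported in $B$ and equals $F$ on $E$. Since $\sigma(B)=B$, the map $f_1\sigma^k\gamma^{-1}F\gamma$ sends $B\setminus E$ onto $f_1(B)\setminus f_0(\overline B)$.
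\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Group}]
The connected group $\mathrm{PU}(n+1,1)$ of M\"obius maps acts on $\hH$ transitively and conformally, and it contains the similarities.

Given $f\in G$, choose a ball $B'\subset\HH$ whose image misses $\infty$. By Lemma~\ref{L:Stable}, for some $k\in\{0,1\}$ the map $\sigma^kf$ agrees on a smaller ball with a compactly supported quasiconformal map $F$. Then
\begin{equation}\label{E:Two}
\sigma^kf=FF',\qquad F'=F^{-1}\sigma^kf,
\end{equation}
and each of the two factors is the identity on a non-empty open set. Hence $G=G_0\cup\sigma G_0$. In particular, $G_0$ contains all squares, and so it contains the M\"obius maps.

Now let $f$ be $K$-quasiconformal. Composing with a path of M\"obius maps, we may assume that $f$ fixes $\infty$ and is normalized. By Lemma~\ref{L:Unif}, we have~\eqref{E:Two} with $F$ and $F'$ of controlled distortion, where $F$ is supported in $B(0,R)$ and $F'=\id$ on $B(0,1)$. The maps
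$$
(\delta_sF\delta_s^{-1})\circ(\delta_s^{-1}F'\delta_s),\qquad0<s\le1,
$$
have controlled distortion. As $s\to0$, the supports of the two factors shrink to $0$ and to $\infty$, so these maps converge to the identity uniformly on $\hH$. This is the required isotopy.

Simplicity follows from the commutator argument of Anderson~\cite{An}. Let $h\in G_0$, $h\ne\id$. After a M\"obius conjugation, $h(B)\cap B=\emptyset$, where $B=B(0,1)$. Let $g$ be one of the generators of $G_0$. It is enough to show that a conjugate of $g$ lies in the normal closure of $h$ in $G_0$. Conjugating by a M\"obius map, we may assume that $g$ is supported in a ball $U$ of radius $1/100$ whose center has norm $1/4$.

Let $b$ be a contactomorphism supported in $B$ that equals $\delta_{1/2}$ on $\frac12B$. The balls $b^j(U)$, $j\ge0$, are disjoint and shrink to 0. Define $a=b^jgb^{-j}$ on $b^j(U)$, and $a=\id$ elsewhere. Each piece is conjugate to $g$ by a dilation, and $\|a(p)\|$ is comparable to $\|p\|$. So $a$ is quasiconformal, and it is supported in $B$. With $[a,b]=aba^{-1}b^{-1}$, we have $g=[a,b]$. The map $ha^{-1}h^{-1}$ is supported in $h(B)$ and hence commutes with $a$ and $b$. Therefore
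$$
g=[a,b]=[[a,h],b],
$$
which is a product of four conjugates of $h^{\pm1}$ by elements of $G_0$.
\end{proof}

\end{document}
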